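\documentclass[12pt]{amsart}
\usepackage{amssymb}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title[Exotic diffeomorphisms of finite order]{A mod $4$ vanishing theorem and exotic diffeomorphisms of finite order}
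\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth involutions on closed simply connected $4$-manifolds which are isotopic to the identity topologically but not smoothly. The manifolds can be taken symplectic and irreducible. The obstruction refines the mod $2$ vanishing theorem of Fang and Nakamura: under a condition on the equivariant index of the Dirac operator, an involution which is smoothly isotopic to the identity forces the Seiberg-Witten invariant to vanish modulo $4$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper asks whether an exotic diffeomorphism of a closed $4$-manifold can have finite order. A diffeomorphism is called \emph{exotic} if it is isotopic to the identity topologically but not smoothly, so this is the Nielsen realization problem for the kernel of $\pi_0\mathrm{Diff}(X)\to\pi_0\mathrm{Homeo}(X)$. Since the first examples of Ruberman \cite{Ru1}, exotic diffeomorphisms have been found in many settings \cite{BK1,KM,BK3,KPT1,Ba2,KPT2}; see \cite{Ko} for a survey.

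Many of these examples are detected by homomorphisms to $\Z$, and such homomorphisms vanish on every periodic map. The result closest to our question is that of Kronheimer and Mrowka \cite{KM}: the Dehn twist along the neck of $K3\#K3$ is exotic, and its isotopy class has order $2$. That class contains no periodic map. Indeed, a power of such a map would be a homologically trivial involution, and a simply connected spin $4$-manifold of non-zero signature has none \cite{Ru2}. As far as we know, no periodic exotic diffeomorphism of a closed $4$-manifold has been found before.

We show that they exist.

\begin{Theorem}\label{thm:main}
Let $a\geq7$, $a\equiv3 \bmod 4$ and $b\geq 3a+9$. There are infinitely many pairwise non-diffeomorphic closed symplectic $4$-manifolds homeomorphic to $a\CP^2\#b\overline{\CP}{}^2$, each of which has a symplectic involution that is topologically isotopic to the identity but not smoothly isotopic to the identity. When $b=3a+9$, these manifolds are irreducible.
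\end{Theorem}

The proof rests on a vanishing theorem, for which we fix some notation. Let $X$ be a closed oriented simply connected smooth $4$-manifold with $b_+\geq2$. Let $c$ be a $\Spinc$-structure with determinant line bundle $L$, and suppose that the virtual dimension
$$
d(c)=\tfrac14\bigl(c_1(L)^2-\Sign(X)\bigr)-(1+b_+)
$$
is zero. The Dirac operator then has complex index $m=(b_++1)/2$.

Let $\iota$ be an orientation-preserving smooth involution of $X$ which is \emph{homologically trivial}, that is, acts as the identity on $H^2(X;\Z)$. Put $G=\langle\iota\rangle\cong\Z_2$, and choose a $G$-invariant metric and a connection on $L$ with $G$-invariant curvature. The lifts of elements of $G$ to $c$ which preserve this connection form a central extension of $G$ by $\U(1)$. This extension splits, so the action lifts to $c$. We write
$$
\ind_G D=k_0\C_0+k_1\C_1,\qquad k_0+k_1=m,
$$
where $\C_0$ and $\C_1$ are the trivial and the sign representation. Changing the lift interchanges $k_0$ and $k_1$. In this situation the theorem of Fang reads as follows.

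\begin{Theorem}[\cite{Fa,Na}]\label{thm:FN}
If $k_0$ and $k_1$ are positive, then $\SW_X(c)\equiv0\bmod 2$.
\end{Theorem}

An isotopy to the identity improves the conclusion.

\begin{Theorem}\label{thm:mod4}
Let $X$, $c$ and $\iota$ be as above, and suppose that $k_0$ and $k_1$ are positive and even. If $\iota$ is smoothly isotopic to the identity, then
$$
\SW_X(c)\equiv0\mod 4.
$$
\end{Theorem}

\begin{Remark}
The isotopy in Theorem~\ref{thm:mod4} is arbitrary. It is not required to pass through periodic maps, or to preserve any structure on $X$.
\end{Remark}

Here is the plan of the proofs. Nakamura \cite{Na} proves Theorem~\ref{thm:FN} by counting dimensions on the fixed point set of a finite dimensional approximation. He concludes that, after an equivariant perturbation, $G$ acts freely on the moduli space. We take over this argument, and then ask for the parity of the number of orbits, which is $\SW_X(c)/2$. This parity is a characteristic class of the bundle $S^2\times_GX$ over $\RP^2$. If $\iota$ is isotopic to the identity, the bundle is pulled back from $S^2$, where the Riemann-Roch formula shows that the class vanishes modulo $2$.

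For Theorem~\ref{thm:main} we have to produce homologically trivial involutions on simply connected manifolds with $b_+>1$ and non-zero Seiberg-Witten invariants. We obtain them by summing a product of two hyperelliptic curves with two rational surfaces. Knot surgery along a torus and its image then gives a $\Spinc$-structure with $(k_0,k_1)=(m-2,2)$ and $\SW=\pm2$.

Several ingredients are borrowed. The $K$-theoretic invariants of families, and the use of their Chern characters to prove divisibility, are due to Baraglia and Konno \cite{BK2}. Their equivariant version, and the contribution of free orbits to it, are studied by Baraglia \cite{Ba1}. Framed bordism classes of moduli spaces are used to obstruct isotopies in \cite{KM,Ba2}, and our obstruction is of the same secondary kind. Families over skeleta of $B\Z_p$ are used to obstruct isotopies in \cite{KPT1}. Knot surgery along an orbit of tori was used by Chen \cite{Ch} to construct periodic maps on manifolds with $b_+=1$.

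Our method is special to the prime $2$, and it needs $b_+\geq7$. We do not know whether there are exotic diffeomorphisms of odd order, or exotic periodic maps on connected sums of copies of $\CP^2$ and $\overline{\CP}{}^2$ with the standard smooth structure.

In \S\ref{sec:family} we recall the finite dimensional approximation for families and derive a relation for families over $S^2$. Theorem~\ref{thm:mod4} is proved in \S\ref{sec:perturb}. The involutions are constructed in \S\ref{sec:construct}, and \S\ref{sec:examples} computes their invariants and proves Theorem~\ref{thm:main}.

\section{The finite dimensional approximation for families}\label{sec:family}

In this section $X$ and $c$ are as in the introduction, and no group acts. Fix an orthogonal splitting $H^2(X;\R)=H^+\oplus H^-$ into a positive and a negative definite subspace, and an isomorphism $H^+\oplus\R\cong\C^m$. For every metric, the projection along $H^-$ identifies the space of self-dual harmonic forms with $H^+$.

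\subsection{Families of monopole maps}\label{subsec:fda}

By a \emph{family} we mean a smooth bundle $\X\to B$ with fiber $X$ over a closed connected manifold, together with a $\Spinc$-structure on the vertical tangent bundle which restricts to $c$ on the fibers. We require that the monodromy act trivially on $H^2(X;\Z)$. The base $B$ need not be orientable. The bundle of self-dual harmonic forms is trivialized by the above projection, and we denote it by $\underline H^+$.

We use the following facts from \cite{BF} and \cite[\S2]{BK2}. A finite dimensional approximation of the monopole map of $\X$ is a $\U(1)$-equivariant map over $B$,
\begin{equation}\label{eq:f}
f\colon (V\oplus F)^+\longrightarrow(W\oplus F\oplus\underline H^+)^+,
\end{equation}
between fiberwise one-point compactifications, which preserves the points at infinity. It has these properties.
\begin{enumerate}
\item $V$ and $W$ are complex vector bundles on which $\U(1)$ acts with weight $1$, and $[V]-[W]\in K(B)$ is the index of the family of Dirac operators.
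\item $F$ is a real vector bundle with trivial $\U(1)$-action, and $f$ restricts to the inclusion on $F$.
\item Two approximations for the same family become homotopic through maps of this form after identity maps of vector bundles are added to them. The pull-back of an approximation is an approximation for the pulled-back family.
\end{enumerate}
If $B$ is a point and $G$ acts on $(X,c)$, then $f$ can be taken $\U(1)\times G$-equivariant, with $[V]-[W]=\ind_GD$; see \cite{Na,Ba1}. For a principal $G$-bundle $P\to B$, the associated map is then an approximation for the family $P\times_GX$.

\subsection{The moduli space}\label{subsec:moduli}

Fix $v\in H^+\setminus\{0\}$. The set $f^{-1}(v)$ is compact, and by (2) it does not meet $F$. Let $\bar V$ be the quotient by $\U(1)$ of the open subset of $(V\setminus0)\times_BF$ on which $f$ is finite. Let $\LL\to\bar V$ be the line bundle associated with the representation of weight $1$. Then $f-v$ defines a section $\bar f$ of
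$$
\bar E=(W\otimes\LL)\oplus F\oplus\underline H^+\longrightarrow\bar V
$$
with compact zero set. After a small compactly supported perturbation, $\bar f$ is smooth near its zero set and transverse to the zero section. Its zero set $\M$ is then a closed manifold of dimension $\dim B$. Write $\pi\colon\M\to B$ for the projection.

The vertical tangent bundle of $\bar V$, plus a trivial line for the $\U(1)$-orbits, is $(V\otimes\LL)\oplus F$. Hence the derivative of $\bar f$ gives an isomorphism over $\M$,
\begin{equation}\label{eq:tangent}
T\M\oplus(W\otimes\LL)\oplus\underline\C^m\oplus F\cong\pi^*TB\oplus(V\otimes\LL)\oplus F.
\end{equation}
Adding one more copy of $F$ to both sides, and regarding $F\oplus F$ as $F\otimes\C$, we obtain a stable complex structure on $T_\pi=T\M-\pi^*TB$. Its class is
\begin{equation}\label{eq:Tpi}
T_\pi=([V]-[W])\otimes\LL-\underline\C^m.
\end{equation}
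Therefore $\pi$ has Gysin maps $\pi_!\colon K(\M)\to K(B)$ and $\pi_*\colon H^*(\M;\Z)\to H^*(B;\Z)$.

When $B$ is a point, $\M$ is a finite set of signed points, and its signed count is $\SW_X(c)$ for a suitable homology orientation \cite{BF}. It follows that $\pi_*1=\SW_X(c)$ for every family.

\subsection{Characteristic classes}\label{subsec:classes}

Put $U=c_1(\LL)$, and define three elements of $H^2(B;\Z)$ by
$$
\kappa(\X)=c_1(\pi_!1),\qquad \nu(\X)=\pi_*U,\qquad \varepsilon(\X)=c_1([V]-[W]).
$$

\begin{Lemma}\label{lem:natural}
These classes depend only on the isomorphism class of the family, and they are natural under pull-back.
\end{Lemma}

\begin{proof}
Adding an identity map to $f$ changes neither $\M$, nor $\LL|_\M$, nor the stable complex structure. A homotopy as in (3), made transverse, gives a compact bordism over $B\times[0,1]$ to which $\LL$ and the stable complex structure extend. Here we keep the same vector $v$ throughout. Gysin images are invariant under such bordisms.

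Given a map $B'\to B$, we may assume that it is smooth and transverse to $\pi$. The fiber product is then a moduli space for the pulled-back family, and Gysin maps commute with transverse base change.
\end{proof}

\begin{Lemma}\label{lem:RR}
For a family over $S^2$,
$$
2\kappa(\X)=m\,\nu(\X)+\SW_X(c)\,\varepsilon(\X).
$$
\end{Lemma}

\begin{proof}
The Riemann-Roch theorem \cite{AH} gives $\operatorname{ch}(\pi_!1)=\pi_*\operatorname{Td}(T_\pi)$. In degree $2$ this reads $2c_1(\pi_!1)=\pi_*c_1(T_\pi)$ rationally, and hence integrally since $H^2(S^2;\Z)$ is torsion free. By \eqref{eq:Tpi} we have $c_1(T_\pi)=mU+\pi^*\varepsilon(\X)$. Now use $\pi_*1=\SW_X(c)$.
\end{proof}

\section{Equivariant perturbation and the mod $4$ vanishing theorem}\label{sec:perturb}

Let $\iota$ be a homologically trivial involution of $X$, lifted to $c$, and assume that $k_0$ and $k_1$ are positive. We take an equivariant approximation \eqref{eq:f} over a point. Since $G$ acts trivially on $H^+$, the section $\bar f\colon\bar V\to\bar E$ is $G$-equivariant.

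\subsection{Fixed point sets}\label{subsec:fixed}

The next lemma is Nakamura's argument \cite[\S3]{Na} in the case we need.

\begin{Lemma}\label{lem:free}
After a small $G$-equivariant perturbation, $\bar f$ is transverse to the zero section, and $G$ acts freely on its zero set $\M_0$.
\end{Lemma}

\begin{proof}
Let $V_j$ and $W_j$ be the $(-1)^j$-eigenspaces of $\iota$, so that $\dim_\C V_j-\dim_\C W_j=k_j$. The fixed point set $\bar V^G$ is open in the disjoint union of the manifolds
$$
(V_j\setminus0)/\U(1)\times F^G\qquad(j=0,1),
$$
which have dimension $2\dim_\C V_j-1+\dim F^G$. Over the $j$-th one, $\bar f$ takes values in the fixed subbundle $(W_j\otimes\LL)\oplus F^G\oplus\underline H^+$, which has rank $2\dim_\C W_j+\dim F^G+b_+$. The dimension minus the rank is
$$
2k_j-1-b_+=2(k_j-m)=-2k_{1-j}<0.
$$
So a small perturbation of $\bar f|_{\bar V^G}$ inside the fixed subbundle has no zeros. We extend it to $\bar V$ and average over $G$. The zero set is now a compact subset of the part on which $G$ acts freely. There we achieve transversality by perturbing the induced section on the quotient.
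\end{proof}

The group $G$ acts complex linearly on $V$ and $W$, trivially on $H^+$, and in the same way on the two copies of $F$ in \eqref{eq:tangent}. Hence the two points of an orbit in $\M_0$ have the same sign, and the signed number of orbits is $\SW_X(c)/2$.

\subsection{The family over $\RP^2$}\label{subsec:RP2}

Let $G$ act on $S^2$ antipodally, and consider the family
$$
\X_\iota=S^2\times_GX\longrightarrow\RP^2.
$$
Put $\lambda=S^2\times_G\C_1$. Its Chern class $w=c_1(\lambda)$ generates $H^2(\RP^2;\Z)\cong\Z_2$.

\begin{Lemma}\label{lem:RP2}
We have
$$
\kappa(\X_\iota)=\tfrac12\SW_X(c)\,w,\qquad\nu(\X_\iota)=0,\qquad\varepsilon(\X_\iota)=k_1w.
$$
\end{Lemma}

\begin{proof}
The index bundle is $k_0\underline\C+k_1\lambda$, which gives the last equality. By Lemma~\ref{lem:free}, we may use $\M=S^2\times_G\M_0$ as the moduli space. It consists of one copy of $S^2$ for each orbit in $\M_0$, and $\pi$ restricts to the double covering on each copy.

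Choose a point $z$ in an orbit. The corresponding copy is the image of $S^2\times\{z\}$, and on it both $\LL$ and the stable complex structure on $T_\pi$ are pulled back from the point $z$. In particular $U|_\M=0$, so $\nu(\X_\iota)=0$. Moreover, the contribution of this copy to $\pi_!1$ is the sign of $z$ times the direct image of the trivial line bundle under the covering. This direct image is $\underline\C\oplus\lambda$. Summing over the orbits, we get $\pi_!1=\frac12\SW_X(c)\,(1+\lambda)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mod4}}\label{subsec:proof}

Write $\RP^2$ as the union of a M\"obius band and a disk, and let $\rho\colon\RP^2\to S^2$ collapse the band. The homomorphism
$$
\rho^*\colon H^2(S^2;\Z)=\Z\longrightarrow H^2(\RP^2;\Z)=\Z_2
$$
is reduction modulo $2$.

Over the core circle of the band, $\X_\iota$ is the mapping torus of $\iota$. Since $\iota$ is smoothly isotopic to the identity, the bundle is trivial over the band. Thus $\X_\iota\cong\rho^*\X'$ as smooth bundles, for some bundle $\X'\to S^2$.

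We check that this holds with $\Spinc$-structures. Since $H^1(X)=0$ and $H^3(S^2)=0$, the class $c_1(L)$ extends to the total space $\X'$. Modulo $2$, the extension differs from $w_2$ of the vertical tangent bundle by a class from the base, and we correct it by such a class. Hence $c$ extends to a vertical $\Spinc$-structure on $\X'$. Its pull-back agrees with the $\Spinc$-structure of $\X_\iota$ on a fiber, so the two differ by a line bundle on $\RP^2$. As $\rho^*$ is surjective, we can remove the difference by twisting with a line bundle on $S^2$. Therefore $\X_\iota\cong\rho^*\X'$ as families.

By Lemmas~\ref{lem:natural} and \ref{lem:RP2}, and because $k_1$ is even, the integers $\nu(\X')$ and $\varepsilon(\X')$ are even, and
$$
\kappa(\X')\equiv\tfrac12\SW_X(c)\mod 2.
$$
The numbers $m=k_0+k_1$ and $\SW_X(c)$ are also even. So both terms on the right in Lemma~\ref{lem:RR} are divisible by $4$. Hence $\kappa(\X')$ is even, and $\SW_X(c)\equiv0\bmod4$. \qed

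\section{Homologically trivial involutions}\label{sec:construct}

Let $a$ and $b$ be as in Theorem~\ref{thm:main}. Put $n=(a-1)/2$ and $r=b-3a-9$. Then $n\geq3$ is odd and $r\geq0$.

We use the following notation. If an involution preserves a surface $C$ and has an isolated fixed point $p$ on $C$, it acts on the normal line to $C$ at $p$ by $\pm1$. We call this sign the \emph{normal weight} at $p$. For a holomorphic involution and a complex curve $C$, blowing up $p$ replaces the normal bundle $N$ of $C$ by $N(-p)$. So it lowers $C\cdot C$ by one and reverses the normal weight at $p$.

\subsection{Rational surfaces}\label{subsec:rational}

\begin{Lemma}\label{lem:rational}
For each $k\geq1$ there is a rational surface $R_k$, obtained from $\CP^1\times\CP^1$ by $4k+3$ blow-ups, with a homologically trivial holomorphic involution and an invariant smooth curve $C_k$ of genus $k$, such that:
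\begin{enumerate}
\item $C_k\cdot C_k=1$, and $R_k\setminus C_k$ is simply connected;
\item the involution is hyperelliptic on $C_k$, with normal weight $+1$ at one fixed point and $-1$ at the other $2k+1$;
\item the class $K_{R_k}+[C_k]$ is $k-1$ times an integral class.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider the involution $(x,y)\mapsto(x,-y)$ of $\CP^1\times\CP^1$ and the curve $y^2Q(x)=P(x)$. Here $P$ and $Q$ are forms of degree $k+1$ whose product has distinct roots. The curve is smooth of genus $k$ and has self-intersection $4k+4$. The involution has $2k+2$ fixed points $p_0,\dots,p_{2k+1}$ on it, all of normal weight $+1$. The sum of the canonical class and the class of the curve is $k-1$ times the class of $\{x=\mathrm{const}\}$.

Blow up each of $p_2,\dots,p_{2k+1}$ once. Blow up $p_1$ successively $2k+3$ times, each time at the point of the proper transform over $p_1$. The involution extends and remains homologically trivial. The proper transform $C_k$ has self-intersection $1$ and satisfies (2) and (3). The last exceptional sphere meets $C_k$ transversely in one point, so the complement of $C_k$ is simply connected.
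\end{proof}

Let $R_n'$ be the result of blowing up $R_n$ at $r$ fixed points which are not on $C_n$. Its involution is still homologically trivial. We give $R_n'$ and $R_1$ invariant K\"ahler forms.

\subsection{The symplectic sum}\label{subsec:sum}

Let $\Sigma$ and $\Sigma'$ be curves of genus $n$ and $1$, with hyperelliptic involutions $\tau$ and $\tau'$. Give $\Sigma\times\Sigma'$ the involution $\tau\times\tau'$ and an invariant product symplectic form. Choose fixed points $x_0\in\Sigma$ and $y_0\in\Sigma'$, and let $Y$ be the blow-up of $\Sigma\times\Sigma'$ in a small invariant ball about $(x_0,y_0)$.

The proper transforms $\hat\Sigma$ of $\Sigma\times\{y_0\}$ and $\hat\Sigma'$ of $\{x_0\}\times\Sigma'$ are disjoint invariant symplectic surfaces of self-intersection $-1$. Each has normal weight $+1$ at the point over $(x_0,y_0)$ and $-1$ at its other fixed points.

Choose an orientation-preserving equivariant diffeomorphism $\hat\Sigma\cong C_n$ which matches the normal weights. The tensor product of the two normal bundles has degree $0$ and weight $+1$ at every fixed point. So it descends to a line bundle of degree $0$ on the quotient sphere, and it is equivariantly trivial. The same holds for $\hat\Sigma'$ and $C_1$.

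We rescale the forms on $R_n'$ and $R_1$ and form the symplectic sums \cite{Go} of $Y$ with $R_n'$ along $\hat\Sigma=C_n$, and with $R_1$ along $\hat\Sigma'=C_1$. The construction uses only the symplectic neighborhood theorem and Moser's argument, and both hold equivariantly. We obtain a symplectic manifold $(X_0,\omega)$ with a symplectic involution $\iota$. There are small invariant disks $D\ni x_0$ and $D'\ni y_0$ such that $X_0$ contains
$$
(\Sigma\setminus D)\times(\Sigma'\setminus D')
$$
with its original form and involution.

\begin{Lemma}\label{lem:X0}
The manifold $X_0$ is simply connected and has odd intersection form, with $b_+=a$ and $b_-=b$. Moreover $\chi(X_0^G)=\chi(X_0)$.
\end{Lemma}

\begin{proof}
The complements of $C_n$ and $C_1$ are simply connected. By van Kampen's theorem, $\pi_1(X_0)$ is the quotient of $\pi_1(Y)=\pi_1(\Sigma)\times\pi_1(\Sigma')$ by the images of $\pi_1(\hat\Sigma)$ and $\pi_1(\hat\Sigma')$. So it is trivial.

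The Euler numbers of $Y$, $R_n'$ and $R_1$ are $1$, $4n+7+r$ and $11$. Their signatures are $-1$, $-(4n+3+r)$ and $-7$. Therefore
$$
\chi(X_0)=8n+15+r,\qquad\Sign(X_0)=-(4n+11+r),
$$
which gives $b_+=2n+1=a$ and $b_-=6n+12+r=b$. The form is odd, because the signature is odd if $r=0$, and there is a sphere of self-intersection $-1$ if $r>0$.

We have $\chi(Y^G)=4(2n+2)+1$. By the Lefschetz formula, the fixed point sets of $R_n'$ and $R_1$ have the same Euler numbers as these surfaces. For each fixed point on a curve along which we sum, a point or an open disk is removed from the fixed point set on each side. Hence
$$
\chi(X_0^G)=(8n+9)+(4n+7+r)+11-2(2n+2)-2\cdot4=8n+15+r.\qedhere
$$
\end{proof}

\subsection{Knot surgery}\label{subsec:knot}

In the sphere $\Sigma/\tau$, take a circle which separates four of the branch points from the image of $D$ and from the other branch points. Its preimage consists of two disjoint circles $\gamma$ and $\tau\gamma$. They cut $\Sigma$ into two connected invariant pieces: a piece $\Sigma_+$ with \emph{four} fixed points, and a piece $\Sigma_-\supset D$. In the same way, choose circles $\delta$ and $\tau'\delta$ which cut $\Sigma'$ into a piece $\Sigma'_+$ with \emph{two} fixed points and a piece $\Sigma'_-\supset D'$. Then
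$$
T=\gamma\times\delta,\qquad \iota T=\tau\gamma\times\tau'\delta
$$
are disjoint Lagrangian tori in $X_0$.

Let $\gamma^*\subset\Sigma\setminus D$ be a circle which crosses each of $\gamma$ and $\tau\gamma$ once, and choose $\delta^*\subset\Sigma'\setminus D'$ similarly. The torus $\gamma^*\times\delta^*$ meets each of $T$ and $\iota T$ in one point. In particular $[T]$ is primitive. By Lemma~\ref{lem:X0} and the Lefschetz formula, $\iota$ has trace $b_2$ on $H^2(X_0)$, so it is homologically trivial. Thus $[\iota T]=[T]$. We also write $T$ for the Poincar\'e dual of this class.

For $q\geq1$, let $E_q$ be the exterior of the $(2,2q+1)$ torus knot. This knot is fibered, and its Alexander polynomial is
$$
\Delta_q(t)=\sum_{i=-q}^q(-1)^{q-i}t^i.
$$
Replace a tubular neighborhood of $T$ by $S^1\times E_q$. In the gluing, $S^1$ and the meridian of the knot go to the push-offs of $\gamma$ and $\delta$ in the product framing, and the longitude goes to the meridian of $T$. Perform the image of this operation at $\iota T$. We call the result $X_q$. It carries an involution, again denoted by $\iota$, which interchanges the two new pieces.

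Let $X^\circ$ be the complement in $X_0$ of the two tubular neighborhoods. There is a degree one map from $E_q$ to the solid torus which is the identity on the boundary and a homology isomorphism. It gives an equivariant map $\varphi\colon X_q\to X_0$ which is the identity on $X^\circ$. We identify the cohomology rings of $X_q$ and $X_0$ by $\varphi^*$.

\begin{Lemma}\label{lem:pi1}
The manifolds $X_0\setminus T$, $X^\circ\cup(S^1\times E_q)$ and $X_q$ are simply connected, where in the second one the piece is attached at $T$ only. The involution $\iota$ of $X_q$ is homologically trivial.
\end{Lemma}

\begin{proof}
Consider a loop $\ell\times\{y\}$ with $\ell\subset\Sigma\setminus D$ and $y$ in the interior of $\Sigma'_-$. Moving $y$ towards $y_0$ inside $\Sigma'_-$, we can push the loop into $R_n'\setminus C_n$ without meeting $T\cup\iota T$. So it is null-homotopic in $X^\circ$. The same is true of loops $\{x\}\times\ell'$ with $x$ in the interior of $\Sigma_-$.

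It follows that the push-offs of $\gamma$ and $\delta$ are null-homotopic in $X^\circ$. So are the two standard generators of the fundamental group of $\gamma^*\times\delta^*$, if we base them in $\Sigma_-\times\Sigma'_-$. The twice punctured torus $(\gamma^*\times\delta^*)\cap X^\circ$ then shows that the meridians of $T$ and $\iota T$ are conjugate up to inversion. Since $X_0$ is simply connected, either meridian normally generates $\pi_1(X^\circ)$. This settles the case of $X_0\setminus T$.

The group $\pi_1(S^1\times E_q)$ is normally generated by $S^1$ and the meridian of the knot. Hence it maps trivially when the piece is attached, and in particular the meridian of $T$ is killed. This settles the other two cases.

The surgery changes neither the Euler number nor the fixed point set. So the Lefschetz formula again shows that $\iota$ is homologically trivial.
\end{proof}

\begin{Lemma}\label{lem:symp}
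The manifold $X_q$ has an $\iota$-invariant symplectic form whose first Chern class is $c_1(X_0,\omega)+2j_0T$ for some integer $j_0$.
\end{Lemma}

\begin{proof}
The involution $\tau$ acts as $-1$ on $H^1(\Sigma;\R)$. So there is a closed $1$-form $\alpha$ with $\tau^*\alpha=-\alpha$ and non-zero period along $\gamma$. By adding anti-invariant exact forms, we arrange that $\alpha$ vanishes near $D$ and restricts to a nowhere zero form on $\gamma$. Choose $\beta$ on $\Sigma'$ in the same way.

The form $\alpha\wedge\beta$ is invariant and extends by zero to $X_0$. For small $s>0$, the form $\omega+s\,\alpha\wedge\beta$ is symplectic, and $T$ and $\iota T$ are symplectic for it. Knot surgery with a fibered knot along a symplectic torus is a symplectic sum with $S^1\times M$, where $M$ is the $0$-surgery on the knot \cite{FS1}. We perform this sum at $T$ and its image at $\iota T$.

The two first Chern classes agree on $X^\circ$. Since $H_2(S^1\times E_q)$ is generated by the class of a push-off of $T$, their difference is a multiple of $T$. The multiple is even, because both classes are characteristic and $T$ is primitive.
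\end{proof}

\section{Examples of exotic involutions}\label{sec:examples}

We now apply Theorem~\ref{thm:mod4} to $(X_q,\iota)$. Here $m=(a+1)/2$ is even and at least $4$. Since $X_q$ is simply connected, we specify a $\Spinc$-structure by the first Chern class of its determinant line bundle.

\subsection{The Seiberg-Witten invariants}\label{subsec:SW}

We write $\SW_X=\sum_c\SW_X(c)e^c$, and we use two known results.

The first is the knot surgery formula \cite{FS1,FS2,Ta3}. Suppose that $b_+(X)>1$, that $T\subset X$ is a homologically essential torus of self-intersection $0$, and that $X$ and $X\setminus T$ are simply connected. Then surgery along $T$ with a knot $K$ multiplies $\SW_X$ by $\Delta_K(e^{2T})$.

The second is Taubes' theorem \cite{Ta1,Ta2}. On a closed symplectic $4$-manifold $(X,\omega)$ with $b_+>1$, the classes $\pm c_1(X,\omega)$ have invariant $\pm1$. Every other class $c$ with $\SW_X(c)\neq0$ satisfies $|c\cdot[\omega]|<|c_1(X,\omega)\cdot[\omega]|$.

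Put $c_0=c_1(X_0,\omega)$, and let $c_{\mathrm{can}}$ be the canonical $\Spinc$-structure of the symplectic form in Lemma~\ref{lem:symp}.

\begin{Proposition}\label{prop:SW}
For $|j|\leq2q$ we have
$$
\SW_{X_q}(c_0+2jT)=\pm(2q+1-|j|).
$$
There is an odd integer $l$ such that $\SW_{X_q}(c_{\mathrm{can}}+2lT)=\pm2$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:pi1} we can apply the knot surgery formula twice, which gives
$$
\SW_{X_q}=\SW_{X_0}\cdot\Delta_q(e^{2T})^2.
$$
Since $T\cdot[\omega]=0$, Taubes' theorem shows that $c_0$ is the only class in $c_0+2\Z T$ with non-zero invariant on $X_0$. So $\SW_{X_q}(c_0+2jT)$ is, up to sign, the coefficient of $t^j$ in $\Delta_q(t)^2$. This coefficient is $(-1)^j(2q+1-|j|)$ for $|j|\leq2q$, and zero otherwise.

The class $c_{\mathrm{can}}=c_0+2j_0T$ has invariant $\pm1$, so $j_0=\pm2q$. Take $l=2q-1-j_0$.
\end{proof}

\subsection{Calculation of $k_0$ and $k_1$}\label{subsec:kj}

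\begin{Lemma}\label{lem:bundle}
There is a $G$-equivariant line bundle $\Lambda$ on $X_q$ with $c_1(\Lambda)=T$, on which $\iota$ acts by $-1$ over exactly eight isolated fixed points, and which is equivariantly trivial near the rest of $X_q^G$.
\end{Lemma}

\begin{proof}
Choose $u\colon\Sigma\to\R/\Z$ with $u\circ\tau=-u$ as follows. Outside thin collars of $\gamma$ and $\tau\gamma$, it is $0$ on $\Sigma_-$ and $1/2$ on $\Sigma_+$. Across the collar of $\gamma$ it increases from $0$ to $1/2$, with $u^{-1}(1/4)=\gamma$. Choose $u'\colon\Sigma'\to\R/\Z$ in the same way.

Compose $u\times u'$ with the map $(\R/\Z)^2\to S^2$ which collapses the two coordinate circles to a point $\infty$. The composite sends $(\Sigma\times D')\cup(D\times\Sigma')$ to $\infty$, so it defines a map $\psi\colon X_0\to S^2$. This map is equivariant for the involution of $S^2$ induced by $-1$, whose fixed points are $\infty$ and $p=(1/2,1/2)$. The point $(1/4,1/4)$ is a regular value with preimage $T$.

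Near $X_0^G$ the map $\psi$ is locally constant. It takes the value $p$ at the $4\times2$ fixed points in $\Sigma_+\times\Sigma'_+$, and the value $\infty$ on the rest of $X_0^G$. The line bundle of the divisor $p$ on $S^2$ has degree $1$, with weight $-1$ at $p$ and weight $+1$ at $\infty$. Its pull-back by $\psi\circ\varphi$, or the dual of this pull-back, is the required bundle.
\end{proof}

\begin{Proposition}\label{prop:index}
Let $l$ be odd and $c=c_{\mathrm{can}}+2lT$. Then $d(c)=0$, and $(k_0,k_1)=(m-2,2)$ for a suitable lift of $\iota$.
\end{Proposition}

\begin{proof}
We have $T\cdot T=0$. Also $c_0\cdot T=0$, since $T$ is Lagrangian, and so $c_{\mathrm{can}}\cdot T=0$. Hence $d(c)=d(c_{\mathrm{can}})=0$ and $k_0+k_1=m$.

An invariant compatible almost complex structure gives a lift of $\iota$ to $c_{\mathrm{can}}$. In the $G$-index formula \cite{AS} for this lift, an isolated fixed point contributes $1/4$ to the trace of $\iota$, and a fixed surface $S$ contributes $(\chi(S)+S\cdot S)/4$. Since $\iota$ is homologically trivial, the Lefschetz formula and the $G$-signature theorem give
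$$
\chi(X_q^G)=\chi(X_q),\qquad\sum_SS\cdot S=\Sign(X_q).
$$
Therefore the trace for $c_{\mathrm{can}}$ is $(\chi(X_q)+\Sign(X_q))/4=m$.

Now $c=c_{\mathrm{can}}\otimes\Lambda^l$. By Lemma~\ref{lem:bundle}, the twist changes eight of the contributions from $1/4$ to $-1/4$ and leaves the others unchanged. So $k_0-k_1=m-4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:main}

By Lemmas~\ref{lem:X0} and \ref{lem:pi1} and Freedman's classification \cite{Fr}, the manifold $X_q$ is homeomorphic to $a\CP^2\#b\overline{\CP}{}^2$. By Lemma~\ref{lem:symp} it is symplectic, and $\iota$ preserves the form. Proposition~\ref{prop:SW} shows that $X_q$ has at least $4q+1$ basic classes, so infinitely many diffeomorphism types occur.

An orientation-preserving homeomorphism of a closed simply connected $4$-manifold which acts trivially on homology is topologically isotopic to the identity. This is the theorem of Perron and Quinn \cite{Pe,Qu}; see also \cite{GGHKP}. By Lemma~\ref{lem:pi1} it applies to $\iota$.

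On the other hand, Propositions~\ref{prop:SW} and \ref{prop:index} provide a $\Spinc$-structure $c$ with
$$
d(c)=0,\qquad (k_0,k_1)=(m-2,2),\qquad\SW_{X_q}(c)=\pm2.
$$
Since $m$ is even and at least $4$, both $k_0$ and $k_1$ are positive and even. By Theorem~\ref{thm:mod4}, $\iota$ is not smoothly isotopic to the identity.

Finally, suppose that $r=0$. We use Usher's theorem \cite{Us}: a symplectic sum along surfaces of positive genus is minimal, provided that neither complement contains a symplectic sphere of self-intersection $-1$ and neither summand is a sphere bundle with the surface as a section.

None of our summands is such a sphere bundle. A symplectic $(-1)$-sphere $S$ in $R_k\setminus C_k$ would satisfy $(K_{R_k}+[C_k])\cdot S=-1$. For $k=1$ and for $k=n\geq3$, this contradicts Lemma~\ref{lem:rational}(3). Every spherical class in $Y$ is a multiple of the exceptional class, which meets $\hat\Sigma$ once, so there is no such sphere in $Y\setminus\hat\Sigma$. The summands $S^1\times M$ in Lemma~\ref{lem:symp} are aspherical. Applying Usher's theorem to the four sums in turn, we see that $X_q$ is minimal. A simply connected minimal symplectic $4$-manifold is irreducible \cite{HK}. \qed

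\begin{Example}
The smallest case is $n=3$, $r=0$ and $q=1$, where the knot is the trefoil. The manifold $X_1$ is homeomorphic to $7\CP^2\#30\overline{\CP}{}^2$. The classes $c_0+2jT$ with $j=-2,\dots,2$ have invariants $1,-2,3,-2,1$, up to a common sign. For $j=\pm1$ we have $k_0=k_1=2$. So $\iota$ acts freely on the moduli space, with an odd number of orbits.
\end{Example}

\begin{thebibliography}{GGHKP}

\bibitem[AH]{AH} M.~F. Atiyah and F.~Hirzebruch, \emph{Riemann-Roch theorems for differentiable manifolds}, Bull. Amer. Math. Soc. \textbf{65} (1959), 276--281.

\bibitem[AS]{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. \textbf{87} (1968), 546--604.

\bibitem[Ba1]{Ba1} D.~Baraglia, \emph{Equivariant Seiberg-Witten theory}, arXiv:2406.00642.

\bibitem[Ba2]{Ba2} D.~Baraglia, \emph{Exotic diffeomorphisms of reducible $4$-manifolds with odd $b_+$}, arXiv:2606.31295.

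\bibitem[BK1]{BK1} D.~Baraglia and H.~Konno, \emph{A gluing formula for families Seiberg-Witten invariants}, Geom. Topol. \textbf{24} (2020), 1381--1456.

\bibitem[BK2]{BK2} D.~Baraglia and H.~Konno, \emph{On the Bauer-Furuta and Seiberg-Witten invariants of families of $4$-manifolds}, J. Topol. \textbf{15} (2022), 505--586.

\bibitem[BK3]{BK3} D.~Baraglia and H.~Konno, \emph{Irreducible $4$-manifolds can admit exotic diffeomorphisms}, preprint, 2024.

\bibitem[BF]{BF} S.~Bauer and M.~Furuta, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants I}, Invent. Math. \textbf{155} (2004), 1--19.

\bibitem[Ch]{Ch} W.~Chen, \emph{On the orders of periodic diffeomorphisms of $4$-manifolds}, Duke Math. J. \textbf{156} (2011), 273--310.

\bibitem[Fa]{Fa} F.~Fang, \emph{Smooth group actions on $4$-manifolds and Seiberg-Witten invariants}, Internat. J. Math. \textbf{9} (1998), 957--973.

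\bibitem[FS1]{FS1} R.~Fintushel and R.~Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

\bibitem[FS2]{FS2} R.~Fintushel and R.~Stern, \emph{Six lectures on four $4$-manifolds}, in: Low dimensional topology, IAS/Park City Math. Ser. \textbf{15}, Amer. Math. Soc., 2009, 265--315.

\bibitem[Fr]{Fr} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[GGHKP]{GGHKP} D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal and M.~Powell, \emph{Pseudo-isotopies of simply connected $4$-manifolds}, preprint, 2023.

\bibitem[Go]{Go} R.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem[HK]{HK} M.~J.~D. Hamilton and D.~Kotschick, \emph{Minimality and irreducibility of symplectic four-manifolds}, Int. Math. Res. Not. (2006), Art. ID 35032.

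\bibitem[KPT1]{KPT1} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic Dehn twists and homotopy coherent group actions}, arXiv:2409.11806.

\bibitem[KPT2]{KPT2} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the $4$-sphere}, arXiv:2611.37808.

\bibitem[Ko]{Ko} H.~Konno, \emph{Diffeomorphism groups and gauge theory for families}, arXiv:2604.15087.

\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, \emph{The Dehn twist on a sum of two $K3$ surfaces}, Math. Res. Lett. \textbf{27} (2020), 1767--1783.

\bibitem[Na]{Na} N.~Nakamura, \emph{Mod $p$ vanishing theorem of Seiberg-Witten invariants for $4$-manifolds with $\Z_p$-actions}, Asian J. Math. \textbf{10} (2006), 731--748.

\bibitem[Pe]{Pe} B.~Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Topology \textbf{25} (1986), 381--397.

\bibitem[Qu]{Qu} F.~Quinn, \emph{Isotopy of $4$-manifolds}, J. Differential Geom. \textbf{24} (1986), 343--372.

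\bibitem[Ru1]{Ru1} D.~Ruberman, \emph{An obstruction to smooth isotopy in dimension $4$}, Math. Res. Lett. \textbf{5} (1998), 743--758.

\bibitem[Ru2]{Ru2} D.~Ruberman, \emph{Involutions on spin $4$-manifolds}, Proc. Amer. Math. Soc. \textbf{123} (1995), 593--596.

\bibitem[Ta1]{Ta1} C.~H. Taubes, \emph{The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem[Ta2]{Ta2} C.~H. Taubes, \emph{More constraints on symplectic forms from Seiberg-Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 9--13.

\bibitem[Ta3]{Ta3} C.~H. Taubes, \emph{The Seiberg-Witten invariants and $4$-manifolds with essential tori}, Geom. Topol. \textbf{5} (2001), 441--519.

\bibitem[Us]{Us} M.~Usher, \emph{Minimality and symplectic sums}, Int. Math. Res. Not. (2006), Art. ID 49857.

\end{thebibliography}
\end{document}
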